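# Rigidity of the Hawking mass and the mean field equation on the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $2<\lambda\le 6$ every solution of $\Delta u=\lambda(1-e^u)$ on $S^2$ is axially symmetric, and that for $\lambda=6$ the only solution is zero. The upper bound on $\lambda$ is sharp. It follows that every stable constant mean curvature sphere with zero Hawking mass in a three-manifold of nonnegative scalar curvature is round, and that a compact orientable mean-convex region bounded by it is a Euclidean ball. This solves Bartnik's rigidity problem for such spheres. We also obtain the hyperbolic, spherical and Lorentzian versions.

## 1. Introduction

Christodoulou and Yau [CY] proved that a volume-preserving stable constant mean curvature (CMC) sphere $\Sigma$ in a three-manifold of nonnegative scalar curvature satisfies $H^2|\Sigma|\le16\pi$. Equivalently, its Hawking mass is nonnegative. Bartnik [Ba, p. 235] raised the problem of rigidity. Sun [Su] reduced it to uniqueness, at $\lambda=6$, for the equation
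$$\Delta u=\lambda(1-e^u)\qquad\text{on the unit sphere }(S^2,g_0).\tag{1}$$

**Previous results.** Gui and Moradifam [GM1] proved that $u\equiv0$ for $2<\lambda\le4$. For $4<\lambda<6$ there are nonconstant solutions. Shi, Sun, Tian and Wei [SSTW] conjectured that for $4<\lambda\le6$ all solutions are even, and hence axially symmetric. Uniqueness at $\lambda=6$ was known under any one of the following extra hypotheses:

- $u$ is small [Su];
- $u$ is even, or $e^u\le2$ [SSTW];
- all hemispheres have the same $e^u$-mass [GHMW];
- the normal derivative of $u$ vanishes somewhere on every great circle [GM2].

Peñuela Diaz [PD] obtained rigidity under a sign condition on the ambient curvature. He also extended the inequality to surfaces of constant spacetime mean curvature (STCMC), with rigidity under a sign, symmetry or near-roundness assumption.

**New results.** We remove these extra hypotheses.

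**Theorem 1.** *Let $2<\lambda\le6$. Every smooth solution of (1) is axially symmetric. If $\lambda=6$, then $u\equiv0$.*

The bound is sharp, since Gui and Hu [GH] constructed solutions without axial symmetry for $\lambda$ arbitrarily close to $6$. We do not address evenness for $4<\lambda<6$.

**Theorem 2.** *Let $(M^3,g)$ have scalar curvature $\mathrm{Sc}\ge2\Lambda$. Let $\Sigma$ be a volume-preserving stable CMC sphere with*
$$H^2=\frac{16\pi}{|\Sigma|}-\frac43\Lambda .$$
*Then $\Sigma$ is round and totally umbilic.*

*Suppose also that $\Sigma=\partial\Omega$, where $\Omega$ is compact, connected and orientable, and that $H\ge0$ for the outward normal. If $\Lambda>0$, assume $\mathrm{Ric}\ge\frac23\Lambda g$ on $\Omega$. Then $\Omega$ is isometric to a geodesic ball in the simply connected space form of curvature $\Lambda/3$.*

**Theorem 3.** *Let $\Sigma$ be a spacelike STCMC sphere, variationally stable in the sense of [PD], in a four-dimensional spacetime satisfying the dominant energy condition. If $|\vec H|^2|\Sigma|=16\pi$, then $\Sigma$ is round. Every compact mean-convex spacelike hypersurface bounded by $\Sigma$ embeds isometrically in Minkowski spacetime, and its maximal globally hyperbolic development is a causal diamond.*

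**Method.** The papers [SSTW, GM2] use the sphere covering inequality to compare $u$ with its reflections, and [GM2] combines this with the hairy ball theorem. We instead compare $u$ with all its rotations by $\pi$. A degree argument shows that one of these is a symmetry (§3). If $u$ is not axially symmetric, it then has two mirror planes, and a Darboux transformation shows that it is a convex function over one of them (§4). Sections 5 and 6 exclude such solutions.

**Notation.** In §§2–6, $u$ solves (1) with $2<\lambda\le6$, so it is real analytic. We put $V=\lambda e^u$. For unit vectors $a$ and $b$, $R_a$ is the reflection in $a^\perp$, and $\sigma_b$ is the *half-turn*, or rotation by $\pi$, about $b$. If $L$ is a Killing field, then $(\Delta+V)Lu=0$.

## 2. Preliminaries

### 2.1 A potential

We recall the Kazdan–Warner identities
$$\int x_ie^u=\int x_iu=0.\tag{2}$$
Indeed, $\nabla x_i$ is conformal, so $\int\Delta u\,\langle\nabla x_i,\nabla u\rangle=0$. This gives $\int x_ie^u=\int x_iu$. Testing (1) with $x_i$ gives $\lambda\int x_ie^u=2\int x_iu$.

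Put $G=\frac\lambda2(e^u-1-u)$ and $\rho=\frac14|\nabla u|^2$. By (2) there is a unique function $\Psi$, orthogonal to the $x_i$, with
$$(\Delta+2)\Psi=(\Delta+\lambda)u=-2G.\tag{3}$$
It has all the symmetries of $u$.

**Lemma 4.** *We have*
$$\nabla^2\Psi+\Psi g_0=\tfrac12\,du\otimes du-(\rho+G)g_0.\tag{4}$$
*Moreover, along every unit-speed great circle,*
$$2u''\le18-V+\tfrac12u'^2.\tag{5}$$

*Proof.* The traces in (4) agree by (3). The trace-free parts have divergences $\frac12d(\Delta+2)\Psi$ and $\frac12\Delta u\,du$, which are equal. A trace-free, divergence-free symmetric two-tensor on $S^2$ vanishes. This proves (4).

Let $d\mu=e^u\,dA/4\pi$, a probability measure with barycentre $0$. Put $t=x\cdot y$ and $k(t)=(1-t)\log(1-t)$. Then
$$u(x)=-\lambda\int\log(1-t)\,d\mu(y)+\text{const},\qquad(\Delta+2)k(t)=2\log(1-t)+3t+1.$$
Since $(\Delta+2)(u-\Psi)=(2-\lambda)u$, it follows that
$$u-\Psi=\tfrac12\lambda(\lambda-2)\int k(t)\,d\mu(y)+\text{an affine function of }x.$$

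Let $e,e'$ be an orthonormal frame at $x$. We have $k''=1/(1-t)$ and $|\nabla t|^2=1-t^2$. Hence
$$\nabla^2(u-\Psi)(e,e)-\nabla^2(u-\Psi)(e',e')\le\tfrac12\lambda(\lambda-2)\int(1+t)\,d\mu=\tfrac12\lambda(\lambda-2).$$
By (4), the left side equals $2u_{ee}-\lambda+V-\frac12u_e^2+\frac12u_{e'}^2$. Since $\lambda^2/2\le18$, we obtain (5). ∎

### 2.2 Nodal sets

At a zero of order $k$, a nontrivial solution of a Schrödinger equation on a surface has a harmonic leading term, and its nodal set consists of $2k$ rays [Ch]. We call the zero *singular* if $k\ge2$. The *faces* of a component $\Gamma$ of the nodal set are the components of $S^2\setminus\Gamma$. They are open discs, and by Euler's formula their number is $2+\sum(k_i-1)$, where the $k_i$ are the orders of the singular zeros on $\Gamma$.

**Lemma 5.** *Let $\sigma$ be a reflection or a half-turn. Let $f\not\equiv0$ be either $u-u\circ\sigma$, or a function $Lu$ that is odd under $\sigma$, with $L$ a Killing field. Then the fixed set of $\sigma$ lies in one component $\Gamma$ of $\{f=0\}$, and one of the following holds:*

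1. *$\Gamma$ is a smooth circle on which $\nabla f\ne0$, and $\sigma$ exchanges its two faces;*
2. *$\Gamma$ is the whole nodal set, it has four faces, and $\sum(k_i-1)=2$.*

*Proof.* **Step 1.** We find a conformal metric $\hat g$ with curvature $K<1$ and area $2\pi\lambda\le12\pi$, and a solution of $\Delta_{\hat g}\hat f+2\hat f=0$ with the same signs and orders of vanishing as $f$. For $f=Lu$, take $\hat g=\frac12Vg_0$ and $\hat f=f$.

In the other case put $n=\lambda/2$. For a positive function $p$, set $g_p=(n+\Delta\log p)g_0$. In a stereographic coordinate let $\Phi=p(1+|z|^2)^n$. Let $D_1,D_2,D_3$ be the leading principal minors of the Hermitian matrix
$$\mathcal H(p)=(\partial_z^j\partial_{\bar z}^k\Phi)_{0\le j,k\le2}.$$
Then $g_p=4D_2D_1^{-2}|dz|^2$. When $D_2>0$, Jacobi's determinant identity $D_1D_3=D_2^2\,\partial_z\partial_{\bar z}\log D_2$ gives
$$K_{g_p}=1-\frac{D_1^3D_3}{2D_2^3}.$$
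Thus $\mathcal H(p)$ is positive definite exactly when $g_p$ is a metric with $K<1$. Since $\mathcal H$ is linear in $p$, this property is preserved under sums.

It holds for $p=e^{-u/2}$, where $g_p=\frac12Vg_0$, and for $p^*=p\circ\sigma$. We take $S=p+p^*$ and $\hat g=g_S$, which has area $4\pi n$. Put
$$\hat f=(p^*-p)/S=\tanh(f/4).$$
The quadratic expression $\mathcal Q(p)=p\Delta p-|\nabla p|^2+np^2$ equals $n$ for both $p$ and $p^*$. Therefore
$$0=\mathcal Q(p^*)-\mathcal Q(p)=\tfrac12S^2\Delta\hat f+\mathcal Q(S)\hat f.$$
Since $\hat g=S^{-2}\mathcal Q(S)g_0$, this is the required equation.

**Step 2.** Let $D$ be a face of $\hat g$-area at most $4\pi$. By Bol's inequality [Bo], a smooth Jordan curve enclosing area $A$ in $D$ has length greater than $I(A)=\sqrt{A(4\pi-A)}$.

The $4\pi$-periodic extension of $I$ is even and subadditive. The area of a smooth open set $\omega\Subset D$ is a signed sum of the areas enclosed by its boundary curves. So $|\partial\omega|>I(|\omega|)$ for every such nonempty $\omega$. Symmetrization onto the unit sphere, whose hemisphere has first Dirichlet eigenvalue $2$, now shows that each nodal domain in $D$ has area greater than $2\pi$.

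Consequently every face has area greater than $2\pi$, and every face containing further zeros has area greater than $4\pi$. If a nodal component has $m$ faces, of which $j$ contain zeros, then $m+j\le5$.

**Step 3.** Let $\Gamma$ be the component through a fixed point of $\sigma$. It is $\sigma$-invariant. In each face, $f$ has one sign near the boundary. Since $f$ is odd, $\sigma$ preserves no face. Thus all fixed points lie on $\Gamma$, and $m$ and $j$ are even. So either $m=2$, or $m=4$ and $j=0$. ∎

## 3. Every solution has a half-turn symmetry

**Proposition 6.** *There is $b\in S^2$ with $u\circ\sigma_b=u$.*

*Proof.* Suppose not. Put $w_b=u-u\circ\sigma_b$, so that $w_{-b}=w_b$. Let $\Gamma_b$ be the nodal component through $\pm b$, and let $C$ be the critical set of $u$.

The order of $w_b$ at $\pm b$ is odd, and $\nabla w_b(\pm b)=2\nabla u(\pm b)$. By Lemma 5, exactly one of the following occurs.

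- *Regular:* $\Gamma_b$ has no singular point.
- *Type I:* $\Gamma_b$ has two nondegenerate saddles $x,\sigma_bx$, joined by four edges.
- *Type II:* $\Gamma_b$ has two such saddles, joined by two edges, and a loop at each saddle.
- *Critical:* exactly one of $\pm b$ lies in $C$. It is a zero of order three and the only singular point.

In the last three cases $\Gamma_b$ is the whole nodal set. Note that $C\cap(-C)=\emptyset$.

**Step 1: disconnected nodal sets.** Let $\mathcal O=-\mathcal O$ be the set of $b$ for which $\{w_b=0\}$ is disconnected. Such a $b$ is regular, and $w_b$ changes sign inside a face. Hence $\mathcal O$ is open. The regular points outside $\mathcal O$ also form an open set.

Near a point of type I, the two saddles persist and have opposite critical values. If these values vanish, the type is still I. Otherwise the two positive faces merge at one saddle and the two negative faces merge at the other, so the nodal set is a single circle. Therefore
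$$\partial\mathcal O\subset\{\text{type II}\}\cup C\cup(-C).\tag{6}$$

**Step 2: a sign on type II.** For $b$ of type II, the half-turn exchanges the two loops. So one loop bounds a positive face and the other a negative face. Each of the two joining edges contains one of $\pm b$, and together they form a circle.

Orient this circle so that $w_b>0$ immediately to the left of its edges. Starting from $b$, let $\varepsilon(b)\in\{\pm1\}$ be the sign of the face bounded by the first loop that we meet. By the Morse lemma, $\varepsilon$ is locally constant on the type II set. Starting from $-b$ we meet the other loop first, so
$$\varepsilon(-b)=-\varepsilon(b).$$

**Step 3: the picture near $C$.** For $b\in C$, the graph $\Gamma_b$ consists of three loops at $b$. The loop through $-b$ is $\sigma_b$-invariant, so it joins opposite rays. By planarity, the other two join adjacent rays.

There is thus a unique unit vector $e(b)$ tangent to the invariant loop such that
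$$w_b=c\operatorname{Im}z^3+O(|z|^5),\qquad c>0,$$
in the positively oriented normal coordinate $z$ at $b$ with real axis $e(b)$. Number the rays $0,\dots,5$, with ray $k$ at angle $k\pi/3$. Then ray $0$ is joined to ray $3$, rays $1,2$ bound a negative loop, and rays $4,5$ bound a positive loop.

This pattern is stable as $b$ varies in $C$, so $e$ is continuous. Extend $e$ to a continuous unit vector field near $C$, and use it to define $z$ at each nearby $b$. The function $w_b$ is odd in $z$. Its linear part is $\operatorname{Im}(\zeta(b)z)$, where
$$\zeta=2\big(du(ie)+i\,du(e)\big).$$

*Claim.* For $b\notin C$ sufficiently close to $C$:

- (a) if $\zeta(b)$ is real and positive, then $b\in\mathcal O$;
- (b) if $\zeta(b)$ is real and negative, then $b\notin\overline{\mathcal O}$;
- (c) if $b$ has type II, then $\varepsilon(b)\operatorname{Im}\zeta(b)>0$.

By compactness it suffices to consider sequences $b_j\to b_0\in C$ with $\zeta(b_j)/|\zeta(b_j)|\to\omega$. Let $c$ be the coefficient at $b_0$, and put $s_j=|\zeta(b_j)/c|^{1/2}$. Fix $\delta$ small and $R$ large. For large $j$, we describe the nodal set of $w_{b_j}$ in three regions.

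- Outside $\{|z|<\delta\}$, it is a small perturbation of that of $w_{b_0}$. It makes the connections $0$–$3$, $1$–$2$ and $4$–$5$.
- On $\{Rs_j\le|z|\le\delta\}$, the term $c\operatorname{Im}z^3$ dominates in scale-invariant $C^1$ norm. The nodal set consists of six nearly radial arcs.
- On $\{|z|\le R\}$, the rescaled functions $w_{b_j}(s_jz)/(cs_j^3)$ converge in $C^2$ to $m_\omega=\operatorname{Im}(z^3+\omega z)$.

The critical points of $m_\omega$ satisfy $z^2=-\omega/3$. They lie on its nodal set exactly when $\omega^3=-1$. So $b_j$ is eventually regular if $\omega^3\neq-1$. Four values of $\omega$ need a closer look. Write $z=x+iy$.

*Case $\omega=1$.* Here $m_1=y(3x^2-y^2+1)$. Its three disjoint nodal arcs join $0$–$3$, $1$–$2$ and $4$–$5$. Hence $b_j\in\mathcal O$, which proves (a).

*Case $\omega=-1$.* Here $m_{-1}=y(3x^2-y^2-1)$. The line $0$–$3$ is crossed by the arcs $5$–$1$ and $2$–$4$. With the outer connections this is a graph of type I. As in Step 1, $b_j$ is either of type I, or regular with connected nodal set. This proves (b).

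*Case $\omega=e^{i\pi/3}$.* The inner picture is that of $m_{-1}$ rotated by $2\pi/3$. The line $2$–$5$ is crossed by the arcs $1$–$3$ and $4$–$0$. If $b_j$ is of type II, its oriented circle runs from the origin to the vertex of the positive loop $4$–$5$, and then out along ray $0$. So $\varepsilon(b_j)=1$.

*Case $\omega=e^{-i\pi/3}$.* The line $1$–$4$ is crossed by the arcs $0$–$2$ and $3$–$5$. The oriented circle first meets the negative loop $1$–$2$. So $\varepsilon(b_j)=-1$ if $b_j$ is of type II.

Type II can occur only in the last two cases, so (c) follows.

**Step 4: degree.** Choose a continuous even function $\kappa$ on $S^2$ that is positive on $\mathcal O$ and negative off $\overline{\mathcal O}$. By (c), Step 2 and a partition of unity, there is a continuous odd function $\eta$ that equals $\operatorname{Im}\zeta$ near $C$ and has the sign of $\varepsilon$ at each point of type II. By (6), the function $\Theta=\kappa+i\eta$ has no zero outside $C\cup(-C)$.

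Let $N$ be a small compact neighbourhood of $C$ with smooth boundary, disjoint from $-N$. On $\partial N$, the functions $\Theta$ and $\zeta$ have the same imaginary part. Where it vanishes, their real parts have the same sign, by (a) and (b). So they have the same total winding number on $\partial N$.

Up to a factor $2$, $\zeta$ is $\nabla u$ written in the frame $(e,ie)$ with its two components interchanged. By the Poincaré–Hopf theorem, this winding number is $-2$.

We have $\Theta(-b)=\overline{\Theta(b)}$. Both the antipodal map and conjugation reverse orientation, so the winding number on $\partial(-N)$ is also $-2$. But the two numbers must sum to zero, because $\Theta$ has no zero outside $N\cup(-N)$. This is a contradiction. ∎

## 4. Two mirrors and convexity

**In §§4–6 we assume that $u$ is not axially symmetric.** Choose coordinates so that $u\circ\sigma_{e_3}=u$. Let $\theta$ and $\varphi$ be colatitude and longitude about $e_3$, and put $Q=\{x_1>0,\ x_2>0\}$.

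The next lemma uses arguments from [GM2] and [SSTW].

**Lemma 7.** *The coordinates can be chosen so that $u$ is even in $x_1$ and in $x_2$, and*
$$u_\varphi<0\ \text{ in }Q,\qquad \partial_3u>0\ \text{ on the equator }\{x_3=0\}.$$

*Proof.* Rotate about $e_3$ so that $\int ux_1x_2=0$. The function $u-u\circ R_{e_1}$ is odd in both $x_1$ and $x_2$. If it were nonzero, Lemma 5 would show that it vanishes only where $x_1x_2=0$. This is impossible, because it is orthogonal to $x_1x_2$. So $u$ is even in $x_1$ and $x_2$.

By Lemma 5 again, $u_\varphi$ has no zero in $Q$. Exchanging $x_1$ and $x_2$ if necessary, it is negative there.

Suppose $u$ were also even in $x_3$. Let $L_i$ be the rotation field about $e_i$. By Lemma 5, each $L_iu/(x_jx_k)$, with $\{i,j,k\}=\{1,2,3\}$, has one sign. Hence so does $L_1u\,L_2u\,L_3u$. On the other hand,
$$(\Delta+V)L_1L_2u=-V\,L_1u\,L_2u .$$
Pairing this with $L_3u$ gives $\int V\,L_1u\,L_2u\,L_3u=0$, a contradiction.

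Thus $w=u-u\circ R_{e_3}\not\equiv0$. A zero of $\partial_3u$ on the equator is a singular zero of $w$. If it lies off the coordinate axes, symmetry gives four singular zeros. If it lies on an axis, there are two, and each has odd order, because $w$ is odd in one local coordinate and even in the other. Both cases contradict Lemma 5. Finally, replace $x_3$ by $-x_3$ if necessary. ∎

**Lemma 8.** *Let $\xi$ be a longitude about any axis, and let $r$ be the distance to that axis. Let $\Omega=\{0<\xi<\pi/\nu\}$ with $\nu\ge1$. Put*
$$\chi=u_{\xi\xi}-\nu\cot(\nu\xi)\,u_\xi,\qquad \mathcal M=\Delta+V-\frac{2\nu^2}{r^2\sin^2\nu\xi}.$$
*Then $\mathcal M\chi=-Vu_\xi^2$. Suppose that $u_\xi\le0$ on $\xi=0$, that $u_\xi=0$ on $\xi=\pi/\nu$, and that $\mathcal Mh\le0$ for some positive function $h$ on $\Omega$. Then $\chi>0$ in $\Omega$.*

*Proof.* Let $k=-\nu\cot\nu\xi$, so that $k''=2kk'$. We have
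$$(\Delta+V)u_{\xi\xi}=-Vu_\xi^2,\qquad(\Delta+V)(ku_\xi)=r^{-2}(2k'u_{\xi\xi}+k''u_\xi)=2k'r^{-2}\chi .$$
Adding these gives the identity.

All $\xi$-derivatives of $u$ are $O(r)$. So the boundary conditions and Taylor's formula give $\chi\ge-c_0\,r\sin\nu\xi$ for some constant $c_0$. For $\epsilon>0$, the function $\eta=\max(-\chi-\epsilon,0)$ therefore has compact support in $\Omega$.

The existence of $h$ implies that the quadratic form of $-\mathcal M$ is nonnegative on $\eta$. Testing the identity with $\eta$ gives
$$\int Vu_\xi^2\,\eta\le\epsilon\int V\eta .$$
Let $\epsilon\to0$. Since $u_\xi\ne0$ almost everywhere, $\chi\ge0$. The strong maximum principle gives $\chi>0$. ∎

Since $u$ is even in $x_2$, we can write $u=F(x_1,x_3)$ with $F$ smooth on the closed unit disc. By Lemma 7, $F_1>0$ in the open half-disc $\{x_1>0\}$.

**Proposition 9.** *The Hessian of $F$ is positive definite in the open disc.*

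*Proof.* Apply Lemma 8 on $Q$ with $\xi=\varphi$, $\nu=2$ and $h=-u_\varphi$. It follows that
$$h_1:=u_{\varphi\varphi}-\cot\varphi\;u_\varphi=(u_{\varphi\varphi}-2\cot2\varphi\;u_\varphi)-\tan\varphi\;u_\varphi>0\quad\text{in }Q.$$
The identity of Lemma 8 with $\nu=1$ gives $(\Delta+V-2/x_2^2)h_1\le0$ on the hemisphere $\{x_2>0\}$. By symmetry and the strong maximum principle, $h_1>0$ on this hemisphere.

Now take any axis in the plane $x_2=0$, and a unit vector $a$ in that plane perpendicular to it. Define $\xi$ by $x\cdot a=r\cos\xi$ and $x_2=r\sin\xi$. For $\nu=1$ the operator $\mathcal M=\Delta+V-2/x_2^2$ does not depend on the axis. So Lemma 8 applies with $h=h_1$, and gives $0<\chi=x_2^2F_{aa}$. ∎

From now on, $(r,\psi)$ are polar coordinates on the disc, with $x_3=r\cos\psi$ and $x_1=r\sin\psi$. Thus $\psi$ is a longitude about $e_2$. The restrictions of $u$ to the two sides of $Q$ are
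$$\alpha(\theta)=u(\sin\theta,0,\cos\theta),\qquad\beta(\theta)=u(0,\sin\theta,\cos\theta),\qquad0\le\theta\le\pi .$$
Since $\beta=F(0,\cos\theta)$ and $F_3(0,0)>0$, convexity shows that $\beta'<0$ on $(0,\pi/2]$ and that $\beta'$ changes sign at most once.

In these coordinates $\Delta u=\sum(\delta_{ij}-x_ix_j)F_{ij}-2rF_r$. On the boundary circle, with unit tangent $T$, we have $\alpha''=\operatorname{Hess}F(T,T)-F_r$. Convexity therefore gives
$$2rF_r\ge V-6,\qquad 2\alpha''\ge\Delta u\ge-V.\tag{7}$$

By Lemma 7, $\alpha'(\pi/2)<0$. By analyticity, $\alpha'$ has a strict sign on some interval $(\pi-\delta,\pi)$. We exclude each sign in turn.

## 5. The case $\alpha'>0$ near $\pi$

**Step 1: $\alpha$ first decreases and then increases.** The function $u_\psi=x_3F_1-x_1F_3$ is odd in $x_1$ and even in $x_2$. The smooth quotient $u_\psi/x_1$ is negative at $e_2$ and nonnegative at $-e_3$. So $u_\psi$ has a singular zero on the circle $\{x_1=0\}$.

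By Lemma 5, $u_\psi$ has exactly two nodal domains in $\{x_1>0\}$, one of each sign, and both are discs. Each is invariant under $R_{e_2}$, so each meets $\{x_2=0\}$ in an interval. Hence $\alpha'$ changes sign exactly once, from negative to positive.

**Step 2: $\Psi_\varphi>0$ in $Q$.** Define the smooth functions
$$P=\frac{\Psi_\varphi}{x_1x_2},\qquad U=-\frac{u_\varphi}{x_1x_2}\ge0 .$$
The off-diagonal component of (4) is $\partial_\theta(\Psi_\varphi/\sin\theta)=\frac12u_\theta u_\varphi/\sin\theta$. Equivalently,
$$\partial_\theta(P\sin\theta)=-\tfrac12u_\theta U\sin\theta.\tag{8}$$
By continuity, (8) also holds on the two sides of $Q$. On each side, $P\sin\theta$ vanishes at both ends, and it is first nondecreasing and then nonincreasing. So $P\ge0$ on $\partial Q$.

Let $X=\nabla\Psi+\Psi x:S^2\to\mathbb R^3$. Then $P=X_2/x_2-X_1/x_1$, and (4) says
$$dX(v)=(\rho-G)v\ \text{ if }v\parallel\nabla u,\qquad dX(v)=-(\rho+G)v\ \text{ if }v\perp\nabla u.\tag{9}$$

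We claim that $Z:=-X_1-Gx_1$ is nonnegative in $Q$. On the side $x_1=0$ it vanishes. On the side $x_2=0$, (9) gives $X_2/x_2=-(\rho+G)$, so $Z=x_1(P+\rho)\ge0$. Along a level curve of $u$, (9) gives
$$dZ=\rho\,dx_1 .$$
In the half-disc, level curves are graphs $x_1=\gamma(x_3)$ with $\gamma$ concave, because $F_1>0$ and $F$ is convex. From any point we can therefore follow the level curve to the boundary with $x_1$ nonincreasing. This proves the claim.

Now consider $J=x_2P=X_2-X_1\tan\varphi$, which is nonnegative on $\partial Q$. Suppose $J$ has a critical point in $Q$. By (8), $u_\theta=0$ there, so $\partial_\varphi$ is parallel to $\nabla u$. Then (9) gives
$$\cos^2\!\varphi\;J_\varphi=(\rho-G)x_1-X_1=\rho x_1+Z>0,$$
a contradiction. So $J$ has no interior minimum, and $J>0$ in $Q$.

**Step 3.** Differentiate (3) in $\varphi$ and test with the spherical harmonic $x_1x_2$:
$$-4\int\Psi_\varphi\,x_1x_2=(\lambda-6)\int u_\varphi\,x_1x_2 .$$
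The left side is negative by Step 2. The right side is nonnegative because $\lambda\le6$. So this case is impossible.

## 6. The case $\alpha'<0$ near $\pi$

### 6.1 A bound at local maxima

**Lemma 10.** *Suppose $\alpha$ has a local maximum at $\theta_*$, and another critical point at distance less than $\pi/4$ from $\theta_*$. Then $V<24$ at $\theta_*$.*

*Proof.* Move from $\theta_*$ to the nearest critical point, with parameter $\tau=3|\theta-\theta_*|\in[0,\ell]$, where $\ell<3\pi/4$. Put $v=V/18$ and $t=-\frac12\,d\alpha/d\tau$. Then $t>0$ on $(0,\ell)$, and $t$ vanishes at both ends. By (5) and (7),
$$v'=-2tv,\qquad v-1-t^2\le2t'\le v .$$
We may assume $v_0:=v(0)>1$.

The ratio $(1+t^2)/v$ has derivative $2t(t'+1+t^2)/v>0$. While this ratio is below $1$ we have $t'>0$. Since $t(\ell)=0$, the ratio reaches $1$ at some $\tau_1\in(0,\ell)$. Put $t_1=t(\tau_1)$.

On $[\tau_1,\ell)$, the function $c=(t^2+v-1)/(2t)$ satisfies
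$$c'=\frac{1+t^2-v}{2t^2}\,t'-v\ge-\frac{(1+t^2-v)^2}{4t^2}-v=-(1+c^2).$$
It starts at $t_1$ and tends to $-\infty$. Hence $\ell-\tau_1\ge\pi/2+\arctan t_1$. This gives $\tau_1<\pi/4-\arctan t_1$, and in particular $t_1<1$.

On $[0,\tau_1]$ we have $t\le\min(t_1,v_0\tau/2)$. Therefore
$$\begin{aligned}\log v_0&=\log(1+t_1^2)+2\int_0^{\tau_1}t\,d\tau\\&<\log(1+t_1^2)+2t_1\Big(\frac\pi4-\arctan t_1\Big)-\frac{2t_1^2}{v_0}\\&=\int_0^{t_1}\Big(\frac\pi2-2\arctan s\Big)ds-\frac{2t_1^2}{v_0}\;\le\;\frac\pi2t_1-\Big(\frac\pi4+\frac2{v_0}\Big)t_1^2 .\end{aligned}$$
The last step uses $\arctan s\ge\pi s/4$ on $[0,1]$. Maximizing over $t_1$ gives
$$\Big(\frac\pi4+\frac2{v_0}\Big)\log v_0<\frac{\pi^2}{16}<0.62 .$$
The left side is increasing for $v_0\ge1$ and exceeds $0.65$ at $v_0=4/3$. So $v_0<4/3$. ∎

### 6.2 Monotonicity in the south

**Lemma 11.** *In the present case, $\alpha'<0$ on $[\pi/2,\pi)$.*

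*Proof.* Otherwise let $\theta_1\in(\pi/2,\pi)$ be the first zero of $\alpha'$ after $\pi/2$, so that $\alpha''(\theta_1)\ge0$. We will apply Lemma 8 about the $e_2$-axis with
$$\Omega=\{\theta_1<\psi<\pi\},\qquad\xi=\psi-\theta_1,\qquad\nu=\frac{\pi}{\pi-\theta_1}>2 .$$

*Boundary conditions.* On $\psi=\pi$ we have $u_\psi=0$ by symmetry. On $\psi=\theta_1$ we have $u_\psi=r\,\partial_au$, where $a=(\cos\theta_1,0,-\sin\theta_1)$. By Lemma 7, $\partial_au(\pm e_2)<0$. In particular $u-u\circ R_a\not\equiv0$.

This difference has a singular zero at $(\sin\theta_1,0,\cos\theta_1)$. It is odd under $R_a$ and even in $x_2$, so the order of that zero is odd, hence at least three. By Lemma 5 there is no other singular zero. So $\partial_au$ has no other zero on the circle $a^\perp$, and $u_\psi\le0$ on $\psi=\theta_1$.

*A bound for $V$.* By (5), $V\le18$ at $\theta_1$. If the maximum of $\lambda e^\alpha$ on $[\theta_1,\pi]$ exceeds $18$, it is attained in the interior, since $\alpha$ decreases near $\pi$. Both endpoints are critical, and one of them is at distance less than $\pi/4$ from the maximum. By Lemma 10, $V\le24$ on this arc.

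By (7),
$$r\partial_r\Big(\frac1V-\frac16\Big)\le3\Big(\frac1V-\frac16\Big).$$
So $r^{-3}(1/V-1/6)$ is nonincreasing in $r$. In $\Omega$ it is at least $-1/8$ at $r=1$. Put $q=x_2^2=1-r^2$. Since $r^3\le(1-q)(1-q/2)$, we get
$$V\le\frac{24}{4-3r^3}\le\frac{24}{1+\frac92q-\frac32q^2}\le\frac{24+36q+180q^2}{(1+3q)^2}\quad\text{in }\Omega.\tag{10}$$
After clearing denominators, the last inequality reads $90q^2+756q^3-270q^4\ge0$, which holds on $[0,1]$.

*A supersolution.* Let $h=r^4\sin^2(\nu\xi)\,y(q)$, where $y=(1+q)/(1+3q)$. Direct differentiation gives
$$\frac{\mathcal Mh}{h}=V-20+\frac{16-4\nu^2}{r^2}+\frac{4q(1-q)y''+(2-22q)y'}{y}.$$
The last term equals $4(21q-1)/(1+3q)^2$. Since $\nu>2$, (10) gives
$$\frac{\mathcal Mh}{h}\le V-\frac{24+36q+180q^2}{(1+3q)^2}\le0 .$$

Lemma 8 now shows that $u_\psi/\sin\nu\xi$ is strictly increasing in $\psi$. On $r=1$ its initial value is $\alpha''(\theta_1)/\nu\ge0$. So $\alpha'>0$ on $(\theta_1,\pi)$, a contradiction. ∎

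### 6.3 Horizontal half-turns

We return to $w_b=u-u\circ\sigma_b$ and its nodal component $\Gamma_b$, now for $b$ on the equator. By Lemma 7, $\nabla w_b(\pm b)\neq0$. The function $w_b$ is invariant under $\sigma_{e_3}$, so both poles are critical points of it. Also $w_b=w_{b'}$, where $b'=e_3\times b$.

**The nodal set is disconnected for every such $b$.** For $b=e_1$ we have $w_b=u-u\circ R_{e_3}$, and $\Gamma_b$ is the equator. By (2), $\int w_bx_3=0$, so $w_b$ changes sign in the northern hemisphere. Thus the nodal set is disconnected. As in §3, this is an open condition on $b$.

Connectedness is also an open condition along the equator. This is clear when $\Gamma_b$ is regular. Otherwise $\Gamma_b$ has exactly two singular points $x,\sigma_bx$, both nondegenerate, and $\sigma_{e_3}$ preserves this pair. They are not $\pm b'$, where the gradient is nonzero, so they are the poles. Then $u(e_3)=u(-e_3)$. For nearby equatorial axes the poles remain nondegenerate singular zeros, and the topology of the nodal set does not change.

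Since the equator is connected, the assertion follows. By Lemma 5, each $\Gamma_b$ is a regular circle. It avoids the poles, and it separates them because $\sigma_b$ exchanges its faces. By continuity from $b=e_1$,
$$w_b>0\ \text{ near }\Gamma_b\text{ on the side containing }e_3.\tag{11}$$

**The diagonal axis.** Take $b=(e_1+e_2)/\sqrt2$. Then
$$w_b(\theta,\varphi)=u(\theta,\varphi)-u(\pi-\theta,\tfrac\pi2-\varphi).$$
This function is even in $x_1$ and $x_2$, and $\partial_\varphi w_b<0$ in $Q$.

The nodal arc through $b$ in $Q$ is therefore a graph $\varphi=\gamma(\theta)$ over an interval $(\theta_0,\pi-\theta_0)$, with $0<\theta_0<\pi/2$. Its ends are exchanged by $\sigma_b$, so they lie on different sides of $Q$. Its four reflected copies form $\Gamma_b$, and $w_b$ has no other zero with $\theta_0\le\theta\le\pi-\theta_0$.

If the northern end were on $\varphi=0$, the negative region $\{\varphi>\gamma(\theta)\}$ would lie on the side containing $e_3$, contrary to (11). So that end is on $\varphi=\pi/2$, which means $\beta(\theta_0)=\alpha(\pi-\theta_0)$.

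By Lemma 11 and the monotonicity of $\beta$, the function $\beta(\theta)-\alpha(\pi-\theta)$ is strictly decreasing on $[0,\pi/2]$. Hence
$$w_b(\theta,\varphi)\ge\beta(\theta)-\alpha(\pi-\theta)>0\qquad\text{for }\theta<\theta_0 .$$
By oddness, $w_b<0$ for $\theta>\pi-\theta_0$. So the nodal set equals $\Gamma_b$ and is connected. This contradiction excludes the second case.

## 7. Proofs of the theorems

**Proof of Theorem 1.** Sections 4–6 show that $u$ is axially symmetric, say $u=u(x_3)$. For $\lambda=6$ we finish with an identity equivalent to one in [SSTW].

By (3), $\Psi$ is orthogonal to $3x_3^2-1$. By (4), $\Psi''=\frac12u'^2$, where primes now denote derivatives in $s=x_3$. Hence
$$0=4\int_{-1}^1(3s^2-1)\Psi\,ds=\int_{-1}^1(1-s^2)^2\Psi''\,ds=\frac12\int_{-1}^1(1-s^2)^2u'^2\,ds .$$
So $u$ is constant, and (1) gives $u=0$. ∎

The passage to geometry follows [CY, Su].

**Corollary 12.** *Let $(\Sigma,h)$ be a Riemannian two-sphere with Gauss curvature $K$, and let $W\ge0$ be continuous. Suppose that*
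$$\int_\Sigma|\nabla f|^2+(K-W)f^2\ \ge\ \frac{12\pi}{|\Sigma|}\int_\Sigma f^2\qquad\text{whenever }\int_\Sigma f=0 .$$
*Then $W=0$ and $h$ is round.*

*Proof.* Scale so that $|\Sigma|=4\pi$. By uniformization and Hersch's lemma [He], we may write $h=e^ug_0$ with each $x_i$ of $h$-mean zero.

Summing the inequality over $f=x_1,x_2,x_3$ gives $8\pi+4\pi-\int W\ge12\pi$. So $W=0$, and each $x_i$ attains equality. Its Euler–Lagrange equation is
$$(2e^{-u}+K-3)x_i=c_i$$
for a constant $c_i$. Evaluating where $x_i=0$ gives $c_i=0$. Thus $K=3-2e^{-u}$.

Since also $K=e^{-u}(1-\frac12\Delta u)$, the function $u$ solves (1) with $\lambda=6$. Theorem 1 gives $u=0$. ∎

**Proof of Theorem 2.** Let $B$ be the second fundamental form and $N$ the unit normal. The Gauss equation and the hypothesis on $H$ give
$$|B|^2+\mathrm{Ric}(N,N)=\frac{12\pi}{|\Sigma|}-K+W,\qquad W=\tfrac12\big(\mathrm{Sc}-2\Lambda+|\mathring B|^2\big)\ge0 .$$
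By stability and Corollary 12, $\Sigma$ is round and umbilic.

If $\Sigma=\partial\Omega$ as in the statement, it therefore has the induced metric and second fundamental form of a geodesic sphere in the model space. The known boundary rigidity theorems say that, under the stated curvature bounds, such an $\Omega$ is the corresponding geodesic ball. These are [ST1, Theorem 1] for $\Lambda=0$, [ST2, Theorem 3.8] for $\Lambda<0$, and [HW, Theorems 2 and 3] for $\Lambda>0$. ∎

**Proof of Theorem 3.** By the second variation formula in [PD, §3], variational stability means that
$$\int_\Sigma|\nabla f|^2+(K-W)f^2\ge\tfrac34|\vec H|^2\int_\Sigma f^2$$
for all $f$ of mean zero. In the notation of that paper,
$$W=\big\|\nabla\log|\theta_\ell|-s_\ell\big\|^2+\mathrm{Ein}(U,U)-\frac{\theta_k}{4\theta_\ell}\|\mathring\chi_\ell\|^2-\frac{\theta_\ell}{4\theta_k}\|\mathring\chi_k\|^2 .$$
This is nonnegative, by the dominant energy condition and because $\theta_\ell\theta_k=-|\vec H|^2<0$. Corollary 12 shows that $\Sigma$ is round.

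Theorem 4.1 of [PD] gives the remaining conclusions, provided that $\mathrm{Rm}(k,\ell,\ell,k)$ does not change sign on $\Sigma$. Its proof shows, before using that hypothesis, that in the equality case
$$-\tfrac12\mathrm{Rm}(k,\ell,\ell,k)=2K-\tfrac12|\vec H|^2 .$$
The right side vanishes because $\Sigma$ is round. So the hypothesis holds automatically. ∎
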